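\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}

\title{An arithmetic obstruction to the local lifting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Local lifting problem, KGB obstruction, metacyclic group, dihedral group, cyclotomic ring}
\subjclass{14H37, 12F10; 11G20, 13F35, 14H30}

\begin{abstract}
We study the rings over which a local action of a non-abelian group $C_q\rtimes C_m$ lifts, where $q$ is a power of the characteristic $p$. We give an obstruction which persists when the KGB obstruction vanishes. If the first ramification jump $b$ exceeds $1$, then the action never lifts over $W(k)[\zeta_q]$, and, when the KGB obstruction vanishes, it lifts over some cyclotomic ring if and only if $b>(m-1)p$. For $q=p\geq 11$ we determine the extensions of $W(k)[\zeta_p]$ over which all such actions lift. In particular, the $D_{125}$-action proposed by Kontogeorgis and Terezakis as a non-liftable example does not lift over $W(k)[\zeta_{125}]$, but it lifts over $W(k)[\zeta_{5^n}]$ for large $n$.
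\end{abstract}
\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$ and a finite group $G$. A \emph{local $G$-action} is an injective homomorphism
\[
\rho:G\hookrightarrow \Aut_k k[[z]].
\]
The letter $R$ will always denote a discrete valuation ring finite over the Witt ring $W(k)$. We say that $\rho$ \emph{lifts over $R$} if it is the reduction of an action of $G$ on $R[[Z]]$. One may ask whether $\rho$ lifts over some $R$ and, more precisely, over which $R$ it lifts.

This article concerns the non-abelian groups $G=C_q\rtimes C_m$, with $q=p^h$ and $p\nmid m$. Let $b$ be the first ramification jump of the subgroup $C_q$. The KGB obstruction of \cite{CGH} vanishes exactly when $b\equiv-1\bmod m$, see \cite[prop.~1.6]{Ob17}. After the proof of the Oort conjecture for cyclic groups by A.~Obus, S.~Wewers \cite{OW} and F.~Pop \cite{Pop}, Obus conjectured that this congruence suffices for lifting over some $R$. The case $q=p$ was known from \cite{BW,BWZ}.

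A.~Kontogeorgis and A.~Terezakis \cite{KT} proposed a further obstruction, coming from the representation $H^0(X,\Omega_X)$ of the Harbater--Katz--Gabber (HKG) curve $X$ of $\rho$. They concluded that a $D_{125}$-action with lower jumps $9,189,4689$ does not lift. H.~Dang and A.~Vasiu \cite{DV} found that the underlying criterion for modules is incorrect: the representation lifts, without $C_q$-invariants, over every $R$ containing
\[
\Lambda=W(k)[\zeta_q].
\]
Proofs of the conjecture of Obus have since been given by T.~Hayashi \cite{Ha} for dihedral groups and by J.~Kalita and A.~Ray \cite{KR} in general. These proofs allow finite extensions of the ring of coefficients.

We show that there is nevertheless an obstruction beyond the KGB obstruction, once the ring is specified. By the result of \cite{DV} just quoted, the lifting problem for the representation does not detect it. In the following statements $G$ is non-abelian, $b\equiv -1 \bmod m$, the ring $R$ contains $\Lambda$, and
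\[
\ell=[R:\Lambda].
\]

\begin{theorem}\label{th:obs}
Suppose that $\rho$ lifts over $R$.
\begin{enumerate}
\item We have $\ell\geq m-1$, and $\ell\geq m$ unless $b=m-1$. In particular $R\neq\Lambda$ if $b>1$.
\item If $b<(m-1)p$, then $b$ divides $\ell$.
\end{enumerate}
\end{theorem}

Our main result is that the threshold $(m-1)p$ is exact, for every $q$ and whatever the higher jumps are. Notice that $p\nmid b$, and that $b>1$ is automatic for $m\geq3$.

\begin{theorem}\label{th:main}
If $b>1$, then the following are equivalent.
\begin{enumerate}
\item $b>(m-1)p$.
\item The HKG curve, with its $G$-action, has a smooth deformation over $k[[\varpi]]$ whose geometric generic fibre has only cyclic stabilizers.
\item There is an $\ell_0$ such that $\rho$ lifts over every $R$ with $\ell\geq\ell_0$.
\item The action $\rho$ lifts over $W(k)[\zeta_n]$ for some $n$.
\end{enumerate}
The bound $\ell_0$ can be chosen to be the same for all $G$-actions over $k$ with given jumps.
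\end{theorem}

For $q=p$ the answer can be made explicit.

\begin{theorem}\label{th:p}
Let $q=p$.
\begin{enumerate}
\item If $b<(m-1)p$, then $\rho$ lifts over $R$ if and only if $b\mid\ell$.
\item If $b>(m-1)p$, then $\rho$ lifts over $R$ whenever $\ell>2m(m+3)p$.
\item Let $p\geq11$. All local $G$-actions with vanishing KGB obstruction lift over $R$ if and only if $\ell$ is divisible by
\[
L=\operatorname{lcm}\{n: 0<n<(m-1)p,\ n\equiv-1\bmod m\}.
\]
\end{enumerate}
\end{theorem}

For the dihedral group $D_p$ this number is $\operatorname{lcm}(1,3,5,\dots,p-2)$. It is natural to hope that theorem \ref{th:p}(1) holds for every $q$, at least for large $\ell$. This is false: in section \ref{sec:examples} we give $D_{27}$-actions with $b=1$ which lift only if $\ell$ is divisible by $2$ or by $5$. Thus the higher jumps matter when $q>p$ and $b<(m-1)p$, and in that range we do not determine all possible rings. We also do not make $\ell_0$ explicit for $q>p$.

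The threshold comes from a lemma on exact differentials, proved in section \ref{sec:exact}. Theorem \ref{th:obs} is proved in section \ref{sec:fixed}. For theorem \ref{th:main} we follow the strategy of \cite{Pop} and first deform in characteristic $p$. This requires control of the ring for cyclic actions, which is supplied in section \ref{sec:cyclic}. The deformation is constructed in section \ref{sec:def}, and the proofs are completed in section \ref{sec:lift}. The results of \cite{DV,Ha,KR,KT} are not used.

\section{Notation}

Let $\tau,\sigma$ generate $C_q,C_m$, with $\sigma\tau\sigma^{-1}=\tau^\alpha$, and let $b=u_1<\dots<u_h$ be the upper jumps of $C_q$. Put $u_0=0$. We recall the following from \cite[rem.~1.7 and sec.~2]{Ob17}. Under our assumptions $\alpha$ has order $m$ modulo $p$, so $p$ is odd, and the numbers
\[
d=\frac{b+1}{m},\qquad \beta=\frac{p-1}{m}
\]
are integers. We have $u_r\geq pu_{r-1}$ and $u_r\equiv-1\bmod m$ for $r\geq 1$. The fixed fields of $C_q$ and $G$ are $k((t))$ and $k((s))$, where $s=t^m$. The extension $k((z))/k((t))$ is given by a Witt vector $(\bar w_1,\dots,\bar w_h)$. Its entries are polynomials in $t^{-1}$ whose exponents are prime to $p$ and congruent to $-1$ modulo $m$, and
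\[
u_r=\max_{i\leq r}\,p^{r-i}\deg_{t^{-1}}\bar w_i.
\]
After replacing $t$ by a $b$-th root of $\bar w_1^{-1}$ we may assume that $\bar w_1=t^{-b}$. The same Witt vector, over $k(t)$, defines the HKG curve $X$.

We write $K$, $\mm$, $\pi$ for the fraction field, the maximal ideal and a uniformizer of $R$. The valuation is normalized by $v(p)=1$, and a bar denotes reduction. Put $\lambda_r=\zeta_{p^r}-1$ and $\lambda=\lambda_h$, so that $v(\lambda)=\ell v(\pi)$. An unramified extension is understood to have separable residue extension.

The local-global principle \cite[th.~3.1]{Ob12} says that a smooth projective curve with a faithful group action lifts over a given $R$ if and only if the local actions of all stabilizers lift over $R$. Tame local actions lift over $W(k)$. We will also use the different criterion, compare \cite[I.3.4]{GM98}.

\begin{lemma}\label{lem:diff}
Let $S$ be a complete discrete valuation ring with residue field $k$. Let $\mathcal B$ be the normalization of $S[[T]]$ in a cyclic extension of degree $p^r$, with geometrically normal generic fibre. Suppose that the extension is unramified at the uniformizer of $S$, and reduces to an extension of $k((t))$ of degree $p^r$ with upper jumps $u_1,\dots,u_r$. Let $c_i$ be the sum of the Artin conductors of a character of order $p^i$ over the points of the geometric generic fibre. Then
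\[
\sum_{i=1}^r (p^i-p^{i-1})c_i\geq\sum_{i=1}^r(p^i-p^{i-1})(u_i+1),
\]
and equality implies $\mathcal B\cong S[[Z]]$.
\end{lemma}
\begin{proof}
The algebra $\mathcal B$ is free over $S[[T]]$, and the left side is the Weierstrass degree of its discriminant. This degree is the order of the discriminant of $\mathcal B\otimes k$, which is the right side plus twice the colength of $\mathcal B\otimes k$ in its normalization.
\end{proof}

In characteristic zero $c_i$ is the number of branch points of the subcover of degree $p^i$.

\section{Exact and logarithmic differentials}\label{sec:exact}

Let $\Ca$ be the Cartier operator. Recall that $\omega$ is exact if and only if $\Ca\omega=0$, and logarithmic if and only if $\Ca\omega=\omega$. For a monic $f\in k[s]$ of degree $d$ put $\omega_f=dt/f(t^m)$. Part (2) of the next lemma is a case of \cite[th.~2.1]{BWZ}.

\begin{lemma}\label{lem:exact}
Let $b=md-1$ be prime to $p$.
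\begin{enumerate}
\item If $b<(m-1)p$ and $\omega_f$ is exact, then $f=s^d$.
\item If $b<(m-1)p$, then $c\,\omega_f$ is logarithmic for some $f$ and some $c\in k^*$.
\item If $b>(m-1)p$, then $\omega_f$ is exact for some $f$ with $f(0)\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inequality $b<(m-1)p$ is equivalent to $d+\beta<p$.

(1) We have $m\omega_f=t^p\,ds/(s^{\beta+1}f)$, so $ds/(s^{\beta+1}f)$ is exact on the $s$-line. Suppose that it has $\kappa$ distinct poles. Integrating its partial fractions gives a primitive which vanishes at infinity and has degree $d+\beta+1-\kappa<p$ as a map to $\mathbb P^1$. The order of this zero is less than $p$, so differentiation shows that it equals $d+\beta$. Hence $\kappa=1$.

(2) Let $c_i$ be the coefficient of $s^{\beta+pi}$ in $f^{p-1}$. Then
\[
\Ca\omega_f=\Big(\sum_{i=0}^{d-1}c_i^{1/p}s^i\Big)\omega_f .
\]
Each $c_i$ is a weighted homogeneous polynomial in the $d$ coefficients of $f$, of weight $(p-1)d-\beta-pi\geq p-d-\beta>0$. The $d-1$ equations $c_1=\dots=c_{d-1}=0$ therefore have a solution $f\neq s^d$. By (1) we have $c_0\neq0$, and a non-zero multiple of $\omega_f$ is fixed by $\Ca$.

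(3) Let $a\equiv-d\bmod p$ with $0\leq a<p$. Since $p\nmid b$, we have $a\neq\beta$. If $a<\beta$, take $f=(s-1)^d$. Then $\omega_f$ is a $p$-th power times the exact form $(s-1)^a dt$. If $a>\beta$, then $d+\beta>p$ forces $d>p$, and we take
\[
f=(s+\beta-a)^{d-p+1}(s+\beta)^{p-1}.
\]
Now $\omega_f$ is a $p$-th power times $(s+\beta-a)^{a-1}(s+\beta)\,dt$. This is exact, because the coefficient of $s^\beta$ is a multiple of $\beta\binom{a-1}{\beta}-(a-\beta)\binom{a-1}{\beta-1}=0$.
\end{proof}

\section{Fixed points and their multipliers}\label{sec:fixed}

B.~Green and M.~Matignon \cite{GM99} showed that the fixed points of an automorphism of order $p$ of the open disc are equidistant if its jump is less than $p$. We will see that the presence of $\sigma$ extends this range to $b<(m-1)p$, and that equidistance then restricts the ring.

\begin{proof}[Proof of theorem \ref{th:obs}]
Choose the parameter $Z$ of the lift so that $\sigma(Z)=\zeta_mZ$. Write
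\[
\tau(Z)-Z=U(Z)P(Z),
\]
where $U$ is a unit and $P\in R[Z]$ is distinguished of degree $b+1$. The roots $\xi$ of $P$ are the fixed points of $\tau$. In characteristic zero a finite stabilizer acts faithfully on the tangent space, so the multiplier $\mu_\xi=1+U(\xi)P'(\xi)$ is a primitive $q$-th root of unity. Thus the roots are simple and
\begin{equation}\label{eq:mult}
v(P'(\xi))=v(\lambda)=\ell v(\pi).
\end{equation}
The point $\zeta_m\xi$ is again a root, with multiplier $\mu_\xi^{\alpha^{\pm1}}$. The $m$ points $\zeta_m^i\xi$ therefore have distinct multipliers, and $P\in R[Z^m]$.

(1) Let $A$ be the minimal polynomial of $\xi$ over $K$. Since $\zeta_q\in K$, all its roots have multiplier $\mu_\xi$. Hence the polynomials $A(\zeta_m^iZ)$, for $0\leq i<m$, are pairwise coprime factors of $P$. The roots of $A$ all have the same valuation, so
\[
v(A(\zeta_m^i\xi))\geq v(\xi)\deg A=v(A(0))\geq v(\pi).
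\]
Using this for $0<i<m$ in eq.~(\ref{eq:mult}) gives $\ell\geq m-1$. Any further root of $P$ other than $\xi$ makes the inequality strict. So equality forces $\deg A=1$ and $b+1=m$.

(2) Let $M$ be the remainder of $U^{-1}$ on division by $P$; then $M(0)$ is a unit. Partial fractions give
\[
\frac{\lambda M(Z)}{P(Z)}=\sum_\xi\frac{a_\xi}{Z-\xi},\qquad a_\xi=\frac{\lambda}{\mu_\xi-1},
\]
and each $a_\xi$ is congruent to a rational integer modulo $\lambda$. Let $\gamma$ be a root of $P$ of least valuation. Substituting $Z=\gamma Y$, we obtain
\begin{equation}\label{eq:pf}
\epsilon F(Y)=\sum_\xi\frac{a_\xi}{Y-\xi/\gamma},\qquad \epsilon=\frac{\lambda}{\gamma^b},\quad F=\frac{M(\gamma Y)}{\gamma^{-b-1}P(\gamma Y)}.
\end{equation}
For the Gauss valuation in $Y$, the function $F$ reduces to $c/f(Y^m)$, where $c\neq0$ and $f$ is monic of degree $d$ with $f(1)=0$. The sum in eq.~(\ref{eq:pf}) is integral, so $0\leq v(\epsilon)<v(\lambda)$. Differentiating it $p-1$ times gives
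\[
\epsilon F^{(p-1)}\equiv-(\epsilon F)^p\bmod\lambda .
\]
If $v(\epsilon)>0$, then $\bar F^{(p-1)}=0$. This means that $\omega_f$ is exact, contrary to lemma \ref{lem:exact}(1). Hence $v(\epsilon)=0$, and eq.~(\ref{eq:pf}) shows that $\bar F$ has only simple poles. As $m>1$, this gives $f(0)\neq0$. All roots of $P$ thus have valuation $v(\gamma)=v(\lambda)/b$. It follows that $v(P(0))/v(\pi)=(b+1)\ell/b$ is an integer, that is, $b\mid\ell$.
\end{proof}

\section{Norms and cyclic actions}\label{sec:cyclic}

We need to know that local $C_q$-actions lift over $\Lambda$ itself. For $h\leq2$ see \cite{SOS,GM98}. The proofs in \cite{OW,Pop} enlarge the ring, so we include an argument for all $h$.

Put $x=1/T$. Let $\KK$ be the completion of $K(x)$ for the Gauss valuation, and let $\OO$ be its valuation ring. Put $\UU=1+\pi xR\langle x\rangle$, where $R\langle x\rangle$ is the ring of restricted power series. Define $V$ and the norm operator $N$ of Coleman's type \cite{Co} on $\KK$ by
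\[
(Vf)(x)=f(x^p),\qquad (Nf)(x^p)=\prod_{\eta^p=1}f(\eta x).
\]
Both are multiplicative and preserve $\UU$, and $NVf=f^p$. On polynomials, $N$ preserves the degree and raises the roots to the $p$-th power. We have $\OO=\bigoplus_{0\leq j<p}x^jV\OO$. Put
\[
\mathcal P=\bigoplus_{0<j<p}x^jk(x^p).
\]
For a rational function of $x$, $\deg$ denotes its pole order at $x=\infty$. The degree of a non-zero element of $\mathcal P$ is prime to $p$.

\begin{lemma}\label{lem:norm}
Let $1\leq n\leq h$.
\begin{enumerate}
\item Let $g\in\OO$ with $\bar g\in\mathcal P$, and let $c\in R$ with $0<v(c)\leq v(\lambda_n)$. Then $N^n(1+cg)=1+c^{p^n}g_1$, where $g_1\in\OO$ and $\bar g_1$ is obtained from $\bar g$ by raising its coefficients to the power $p^n$.
\item Let $\Psi\in\UU$, and suppose that its coefficients at exponents prime to $p$ lie in $\lambda_n\mm$. Then $N^n\Psi=(N^{n-1}\psi)^p$ for some $\psi\in\UU$.
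\end{enumerate}
\end{lemma}
\begin{proof}
(1) Expand $\prod_\eta(1+cg(\eta x))$ in powers of $c$. For $0<i<p$ the coefficient of $c^i$ is a trace from $\OO$ to $V\OO$, so it lies in $p\OO$. For $i=1$ it lies in $p\mm\OO$, since $\bar g\in\mathcal P$. The coefficient of $c^p$ reduces to $\bar g^p$. As $v(pc)\geq v(c^p)$ whenever $v(c)\leq v(\lambda_1)$, this proves the case $n=1$, which can be iterated.

(2) Write $\Psi=V\psi_0\cdot(1+\epsilon)$, where $\psi_0\in\UU$ and $\epsilon=\sum_{p\nmid j}\epsilon_jx^j$ has coefficients in $\lambda_n\mm^i$, with $i\geq1$. Put $\zeta=\zeta_{p^n}$ and $g=1+\sum\epsilon_jx^j/(\zeta^j-1)$. Then $g(\zeta x)/g(x)=1+\epsilon/g$ lies in the kernel of $N^n$, and it is congruent to $1+\epsilon$ modulo $\lambda_n\mm^{i+1}$. Dividing by it and repeating, we find in the limit that $\Psi\in V\UU\cdot\ker N^n$.
\end{proof}

The next lemma is a form of the pole estimate for the differential Swan conductor \cite[cor.~5.15]{OW}. We prove it by Dwork's method of expanding at a generic point.

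\begin{lemma}\label{lem:pole}
Let $f\in K[x]$ have at most $\nu$ distinct zeros in $|x|>1$. Suppose that $f=f_0(1+cg)^{p^{r-1}}$, where $f_0\in\OO^*$ has a $p^r$-th root in an unramified extension of $\KK$, where $0<v(c)<p/(p-1)$, and where $g\in\OO$ satisfies $0\neq\bar g\in\mathcal P$. Then $\deg\bar g\leq\nu$.
\end{lemma}
\begin{proof}
Write $(f(x+y)/f(x))^{1/p^r}=\sum_j\gamma_j(x)y^j$. Let $B$ be the squarefree part of $f$, scaled so that $v(B)=0$. Then $B^j\gamma_j$ is a polynomial of degree at most $j(\deg B-1)$, and $\deg\bar B\geq\deg B-\nu$. So a non-zero reduction of a constant multiple of $\gamma_j$ has degree at most $j(\nu-1)$.

The Taylor map $\OO\to\OO[[y]]$ extends to unramified extensions by Hensel's lemma. Hence $(f_0(x+y)/f_0(x))^{1/p^r}$ has integral coefficients. The remaining factor is $(1+cy\Xi)^{1/p}$, where $\Xi\in\OO[[y]]$ and $\Xi(0)$ reduces to the derivative $\bar g'$. Writing $s_p(i)$ for the sum of the $p$-adic digits of $i$, we have
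\[
v\Big(\binom{1/p}{i}c^i\Big)=-i\Big(\frac p{p-1}-v(c)\Big)+\frac{s_p(i)}{p-1}.
\]
If $j$ is a large power of $p$, then the minimum over $0\leq i\leq j$ is attained only at $i=j$. A constant multiple of $\gamma_j$ therefore reduces to $(\bar g')^j$, which has degree $j(\deg\bar g-1)$.
\end{proof}

Recall that, for $g\in\OO$, the equation $y^p=1+\lambda_1^pg$ is unramified over $\KK$ and reduces to the Artin--Schreier equation with right side $\bar g$.

\begin{proposition}\label{prop:cyclic}
For odd $p$, every local $C_q$-action lifts over $\Lambda$.
\end{proposition}
\begin{proof}
Take $R=\Lambda$. Let $u_1,\dots,u_h$ be the upper jumps of the action, and let $(\bar w_1,\dots,\bar w_h)$ be a Witt vector over $k[x]$ defining it. The corresponding \'etale cover of $\Spec k[x]$ lifts to an \'etale $C_q$-cover of $\Spec\Lambda\langle x\rangle$, which is split at $x=0$. Over the principal ideal domain $K\langle x\rangle$ it has an equation $y^q=\Theta$ with $\Theta\in\UU$.

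\emph{Step 1: $\Theta\in N^h\UU$.} The cyclic algebra over $\Lambda\langle x^{\pm1}\rangle$ attached to this cover and to the unit $x$ is an Azumaya algebra. Its reduction is a matrix algebra by Tsen's theorem, and lifting idempotents shows that it is itself a matrix algebra. Over $K\langle x^{\pm1}\rangle$ it is generated by $q$-th roots of $\Theta$ and of $x$ which commute up to a primitive $q$-th root of unity. So it is also the cyclic algebra attached to the extension $K\langle x^{\pm1/q}\rangle$ and to the unit $\Theta$. As this extension is a principal ideal domain, $\Theta$ is the norm of one of its units. Such a unit is uniquely the product of a monomial, an element of $\UU$ evaluated at $x^{1/q}$, and an element of $\UU$ evaluated at $x^{-1/q}$. The norm respects this factorization, so $\Theta=N^h\Phi_0$ with $\Phi_0\in\UU$.

\emph{Step 2: the induction.} We will construct polynomials $P_r\in\UU$ of degree at most $u_r-u_{r-1}$, and series $\Phi_r\in\UU$, such that
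\begin{equation}\label{eq:ind}
\Theta=f_r\cdot(N^{h-r}\Phi_r)^{p^r},\qquad f_r=P_1P_2^p\cdots P_r^{p^{r-1}}.
\end{equation}
This will prove the proposition. Indeed, $y^q=f_h$ then has the required reduction at the Gauss point. Its subcover of degree $p^i$ has at most $u_i+1$ branch points, counting $x=\infty$, so lemma \ref{lem:diff} applies.

Suppose that eq.~(\ref{eq:ind}) holds for $r-1$. Put $n=h-r+1$ and $\delta=\lfloor u_r/p\rfloor-u_{r-1}\geq0$. Consider the pairs $(A,\phi)$ of polynomials over $\Lambda$ with
\begin{equation}\label{eq:pade}
\deg A\leq u_r-u_{r-1},\quad\deg\phi\leq u_r/p,\quad A\equiv\Phi_{r-1}V\phi\bmod x^{u_r+1}.
\end{equation}
These are $u_r+1$ linear equations in $u_r+\delta+2$ unknowns. Their solutions form a saturated module of rank at least $\delta+1$, and each solution satisfies $\bar A=\bar\phi(x^p)$. The polynomials $\bar\phi$ thus form a vector space of dimension at least $\delta+1$.

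\emph{Step 3: analysis of a solution with $\bar A\neq0$.} Put $\Psi=A/\Phi_{r-1}$ and $\nu=u_r-\deg\bar A$. The polynomial
\[
f=f_{r-1}(N^nA)^{p^{r-1}}=\Theta\,(N^n\Psi)^{p^{r-1}}
\]
has at most $\nu$ distinct zeros in $|x|>1$. Write $\Psi=V\psi+\epsilon$, where $\epsilon$ collects the terms with exponent prime to $p$. Then $\bar\epsilon=0$, and all exponents in $\epsilon$ exceed $u_r$ by eq.~(\ref{eq:pade}). Choose $c$ with $v(c)=\min(v(\epsilon),v(\lambda_n))$, and write $\Psi=V\psi\cdot(1+cg)$. The element $\bar g=\overline{(\epsilon/c)}/\bar A$ of $\mathcal P$ is either zero or of degree greater than $\nu$. By lemma \ref{lem:norm}(1),
\[
f=\Theta\,(N^{n-1}\psi)^{p^r}(1+c^{p^n}g_1)^{p^{r-1}} .
\]
Lemma \ref{lem:pole} excludes $v(c)<v(\lambda_n)$. So $v(c^{p^n})=v(\lambda_1^p)$, and $y^{p^r}=f$ is unramified at the Gauss point. Its reduction is given by $(\bar w_1,\dots,\bar w_{r-1},\bar w_r+\theta)$, where $\theta$ is $\bar g_1$ times a non-zero constant.

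Let $u^*$ be the last upper jump of this reduction at $x=\infty$, with $u^*=0$ if it is unramified there. The subcovers of degree $p^i<p^r$ have at most $u_i+1$ branch points. The whole cover has at most $\nu+1$ branch points in $|T|<1$. Lemma \ref{lem:diff} therefore gives the second inequality in
\begin{equation}\label{eq:ustar}
pu_{r-1}\leq u^*\leq\nu .
\end{equation}

\emph{Step 4: conclusion.} By eq.~(\ref{eq:ustar}), every non-zero $\bar\phi$ has degree at most $\delta$. Comparing dimensions, we find a solution with $\bar A=1$, which we scale so that $A\in\UU$. For this solution $\nu=u_r$. If $\bar g\neq0$, then $u^*=\deg\theta>u_r$, contrary to eq.~(\ref{eq:ustar}). Hence $v(\epsilon)>v(\lambda_n)$, and lemma \ref{lem:norm}(2) gives $N^n\Psi=(N^{n-1}\Phi_r)^{-p}$ for some $\Phi_r\in\UU$. Now eq.~(\ref{eq:ind}) holds with $P_r=N^nA$.
\end{proof}

\section{Deformations of HKG-covers in characteristic $p$}\label{sec:def}

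We now move all the wild ramification away from the fixed points of $\sigma$. For dihedral actions with every $u_r\equiv-1\bmod 2p$ this was done in \cite{KR}. The Cartier operator is used to deform towers of cyclic covers in \cite{Da}.

For a Witt vector $w=(w_1,w_2,\dots)$ put
\[
\omega_r(w)=\sum_{i=1}^rw_i^{p^{r-i}-1}dw_i .
\]
This expression is additive in $w$, see \cite{Se}. It satisfies $\Ca\omega_r(w)=\omega_{r-1}(w)$, where $\omega_0=0$.

\begin{lemma}\label{lem:cond}
Let $F$ be algebraically closed of characteristic $p$, let $w\in W_r(F((t)))$, and let $e\geq0$. If $p^{r-i}\ord w_i\geq-pe$ for all $i$ and $\ord\omega_r(w)\geq-e-1$, then the upper jumps of the extension defined by $w$ are at most $e$.
\end{lemma}
\begin{proof}
Assign the weight $p^{r-i}j$ to the vector with the single entry $at^{-j}$ in position $i$. Modulo $W_r(F[[t]])$, the vector $w$ is a sum of such vectors of weight at most $pe$, with at most one for each pair $(i,j)$. A term with $p\mid j$ contributes nothing to $\omega_r(w)$. It is the Frobenius image of a term of weight at most $e$, by which it may be replaced. The terms with $p\nmid j$ contribute to $\omega_r(w)$ monomials with the distinct pole orders $p^{r-i}j+1$, so they have weight at most $e$. A sum of terms of weight at most $e$ has upper jumps at most $e$.
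\end{proof}

\begin{proposition}\label{prop:def}
Condition (1) of theorem \ref{th:main} implies condition (2).
\end{proposition}
\begin{proof}
Let $S=k[[\varpi]]$. We replace $S$ by finite extensions whenever we need roots of polynomials or apply $\Ca$. The form $\bar\omega_r=\omega_r(\bar w)$ lies in $k[[s]]^*\,dt/t^{u_r+1}$. We construct by induction distinguished polynomials $B_r,E_r\in S[s]$, and functions $w_r\in E_r^{-p}\,tS[s]$ which vanish at $t=\infty$ and reduce to $\bar w_r$, with the following properties:
\begin{itemize}
\item[(a)] $\deg_tB_r=u_r+1$ and $B_r(0)\neq0$;
\item[(b)] $B_r\mid E_r^p$ and $E_{r-1}^p\mid E_r$, where $E_0=1$, and $\ord_\xi E_r<\ord_\xi B_r$ at every root $\xi$ of $E_r$;
\item[(c)] $\omega_r(w)\in S[[s]]^*\,dt/B_r$.
\end{itemize}

\emph{Step 1.} We first find $B_r,E_r$ and a lift $\omega'\in S[[s]]^*dt/B_r$ of $\bar\omega_r$ with $\Ca\omega'=\omega_{r-1}(w)$.

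For $r=1$, take $f$ from lemma \ref{lem:exact}(3) and put
\[
B_1=\varpi^{md}f(s/\varpi^m)=\prod_\xi(t-\xi)^{n_\xi},\qquad E_1=\prod_\xi(t-\xi)^{\lceil n_\xi/p\rceil}.
\]
Let $\omega'=-b\,dt/B_1$. An exact form has no simple poles, so $n_\xi\geq2$ and (b) holds.

For $r>1$, write $B_{r-1}=\prod(t-\xi)^{n_\xi}$ and $\omega_{r-1}(w)=M_0\,dt/B_{r-1}$. The polynomial $D_0=\prod(t-\xi)^{p(n_\xi-1)+1}$ lies in $S[s]$, and its degree in $t$ is at most $pu_{r-1}+1$. So $u_r+1-\deg_t D_0=m(j+pe)$ with $0\leq j<p$ and $e\geq0$. Choose one root $\xi$ and put $D=D_0(s-\xi^m)^j$. Then $D\mid B_{r-1}^p$.

Let $M\in S[[s]]^*$ lift $t^{u_r+1}\bar\omega_r/dt$, and define $Q$ by
\[
\Ca\big(MB_{r-1}^pD^{-1}dt\big)=QM_0\,dt .
\]
Since $p\equiv1\bmod m$, we have $Q\in S[[s]]$. The definition says that $\Ca(Mdt/D)=Q\,\omega_{r-1}(w)$. As $Mdt/D$ reduces to $s^{pe}\bar\omega_r$, we get $\bar Q=s^e$. Moreover, $Q(0)\neq0$ if and only if the coefficient of $t^{p-1}$ in $MB_{r-1}^p/D$ is non-zero. The constant term of $B_{r-1}^p/D$ is non-zero, so we can arrange this by adding $\varpi s^\beta$ to $M$ if necessary. Let $Q_0$ be the distinguished polynomial of $Q$. Then
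\[
B_r=DQ_0^p,\qquad E_r=E_{r-1}^pQ_0,\qquad\omega'=\frac{M\,dt}{DQ^p}
\]
have the required properties.

\emph{Step 2.} We now find $w_r$. The form $\eta=\omega'-\sum_{i<r}w_i^{p^{r-i}-1}dw_i$ is killed by $\Ca$, and $E_r^p\eta\in S[[s]]dt$ by (b). Hence $E_r^p\eta=dH$ with $H\in tS[[s]]$. The series $\bar H$ has the same derivative as $\bar E_r^p\bar w_r$, which is a polynomial of degree less than $\deg E_r^p$. After changing $H$ by an element of $tS[[s]]\cap S[[t^p]]$, we may assume that $\bar H=\bar E_r^p\bar w_r$. Weierstrass division gives $H=E_r^pH_1+H_0$, with $H_0\in tS[s]$ of degree less than $\deg E_r^p$ and $\bar H_1=0$. Put $w_r=H_0/E_r^p$. Then $\omega_r(w)=\omega'-dH_1$, which gives (c).

\emph{Step 3.} Let $\mathcal X$ be the normalization of $\mathbb P^1_S$ in the extension defined by $w=(w_1,\dots,w_h)$, with $S$ so large that its generic fibre is smooth. The substitution $t\mapsto\zeta t$, for $\zeta\in\mu_m\subset\mathbb F_p^*$, multiplies $w$ by the Teichm\"uller representative of $\zeta$. So $G$ acts on $\mathcal X$.

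At a root $\xi$ of $B_r$, lemma \ref{lem:cond} applies to $(w_1,\dots,w_r)$ with the bound $\ord_\xi B_r-1$, by (b) and (c). The conductors of a character of order $p^r$ therefore add up to at most $\deg_tB_r=u_r+1$. By lemma \ref{lem:diff}, $\mathcal X$ is smooth above the point $t=0$ of the special fibre. It is \'etale above the other points, so it is a smooth deformation of $X$. Finally, the generic $C_q$-cover is unramified above $t=0$ and $t=\infty$. Every stabilizer on the generic fibre is thus a subgroup of $C_q$ or a conjugate of $C_m$.
\end{proof}

\section{Lifting over a prescribed ring}\label{sec:lift}

\begin{proof}[Proof of theorem \ref{th:main}]
We have seen that (1) implies (2), and clearly (3) implies (4). If (4) holds, then $\rho$ lifts over a ring for which $\ell$ is a power of $p$, since $W(k)$ contains the roots of unity of order prime to $p$. As $b>1$ is prime to $p$, theorem \ref{th:obs}(2) gives (1).

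Assume (2). The genus $g$ of $X$ is at least $(p-1)(b-1)/2\geq2$. Let $\HH$ be the $\Lambda$-scheme of smooth tricanonically embedded curves of genus $g$ with a faithful action of $G$. It is separated and of finite type by \cite{DM}. Its generic fibre is smooth, since in characteristic zero equivariant deformations of curves are unobstructed. The curves with cyclic stabilizers form an open subset $\Omega$ of $\HH_k$, and by assumption $X$ defines a point in the closure of $\Omega$.

A cyclic subgroup of $G$ is either a $p$-group or of order prime to $p$. By proposition \ref{prop:cyclic} and the local-global principle, every point of $\Omega(k)$ lifts to $\HH(\Lambda)$. N\'eron's smoothening theorem \cite[sec.~3.1, th.~3]{BLR} provides a proper morphism $\HH'\to\HH$ such that every $\Lambda$-point of $\HH$ lifts to the $\Lambda$-smooth locus of $\HH'$. Let $\Sigma$ be the closure of the special fibre of this smooth locus. The image of $\Sigma$ is closed and contains $\Omega(k)$. So some point $y\in\Sigma(k)$ lies above the point defined by $X$.

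We finish with the approximation argument of Tougeron and Elkik \cite{El}. Let $\Spec\Lambda[Y_1,\dots,Y_n]/I$ be an affine chart of $\HH'$ containing $y$, and let $\Sigma_0$ be an irreducible component through $y$ of the part of $\Sigma$ in this chart. The scheme $\HH'$ is smooth over $\Lambda$ at the generic point of $\Sigma_0$. So there are $F_1,\dots,F_e\in I$, an $e\times e$ minor $\Delta$ of their Jacobian matrix, and a polynomial $D$, such that
\[
DI\subset(F_1,\dots,F_e),\qquad D\Delta\neq0\text{ on }\Sigma_0 .
\]
Cut $\Sigma_0$ down to a curve by general hyperplanes through $y$, and take a branch of this curve at $y$. We obtain an arc $\Spec k[[\varpi]]\to\Sigma_0$ centred at $y$. By B\'ezout's theorem, $D\Delta$ vanishes along it to order at most $c=\deg\Sigma_0\cdot\deg(D\Delta)$. (If $\Sigma_0$ is a point, take the constant arc.)

Now let $\ell>2c$. Since $R/\lambda R\cong k[[\varpi]]/(\varpi^\ell)$ as $\Lambda$-algebras, the arc gives a point $a\in R^n$ reducing to $y$, at which $I$ vanishes modulo $\pi^\ell$ and $v(D(a)\Delta(a))\leq c\,v(\pi)$. Newton's lemma gives a common zero $a'\equiv a\bmod\pi^{\ell-c}$ of $F_1,\dots,F_e$. Then $D(a')\neq0$, so $I$ vanishes at $a'$. This is a lift of $X$, and hence of $\rho$, over $R$. Finitely many charts and components suffice for all points $y$, so $c$ is bounded in terms of $\HH$ alone. This proves (3) and the last assertion.
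\end{proof}

For $q=p$ we can write down equations. In the rest of the proof of theorem \ref{th:p} we have $\lambda=\lambda_1$. For $\zeta\in\mu_m(R)$, let $a_\zeta$ be an integer congruent to $\zeta^{-1}$ modulo $p$.

\begin{lemma}\label{lem:crit}
Let $q=p$, let $y_0\in K(T)$ reduce to $1$, and put $y=\prod_{\zeta\in\mu_m}y_0(\zeta T)^{a_\zeta}$. Suppose that $y$ has at most $b+1$ zeros and poles of order prime to $p$, and that
\[
dy/y\equiv c_0\lambda\,dT/T^{b+1}\bmod\lambda\mm
\]
for some $c_0\in R^*$. Then $\rho$ lifts over $R$.
\end{lemma}
\begin{proof}
Write $y=V\psi\cdot(1+\epsilon)$ with $\epsilon\in\bigoplus_{0<j<p}x^jV\OO$. We have $d(V\psi)\equiv0\bmod p$, and differentiation is injective on $\mathcal P$. So the congruence shows that $\epsilon=\lambda g$, where $\bar g$ is a non-zero multiple of $x^b$. By lemma \ref{lem:norm}(1), the cover $Y^p=Ny$ reduces to an Artin--Schreier cover whose right side is a non-zero multiple of $t^{-b}$. It has at most $b+1$ branch points, so it is smooth by lemma \ref{lem:diff}.

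Modulo $p$-th powers, $y(\zeta T)$ is a power of $y(T)$. The operator $N$ commutes with $T\mapsto\zeta T$, because $\zeta^p=\zeta$. The cover is therefore Galois over $R[[T^m]]$. Up to rescaling $t$, its reduction is the extension $k[[z]]/k[[s]]$.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:p}]
(1) Necessity is theorem \ref{th:obs}. If $b\mid\ell$, choose $\gamma\in R$ with $\gamma^b=\lambda$. By lemma \ref{lem:exact}(2) there is an identity
\[
c\,\omega_f=\sum_\xi\frac{n_\xi\,dt}{t-\xi},
\]
with $b+1$ distinct points $\xi\in k^*$ and integers $n_\xi$. Necessarily $n_{\zeta\xi}\equiv\zeta n_\xi\bmod p$ for $\zeta\in\mu_m$. Put $y_0=\prod(1-\gamma[\xi]/T)^{n_\xi}$, where $\xi$ runs over representatives of the $\mu_m$-orbits and $[\xi]$ is the Teichm\"uller lift. Then
\[
\frac{dy}{y}\equiv\frac{[c]\,\gamma^b\,dT}{\prod_\xi(T-\gamma[\xi])}\bmod p,
\]
with the product taken over all $\xi$, and lemma \ref{lem:crit} applies.

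(2) Write $d=d'+pe$, where $p-\beta<d'\leq(m+2)p$ and either $e=0$ or $1<e\equiv1\bmod m$. Take $f$ of degree $d'$ from lemma \ref{lem:exact}(3). Over $S=k[[\varpi]]$ put
\[
B=\varpi^{md'}f(s/\varpi^m)\prod_{\zeta\in\mu_m}(t^e-\zeta\varpi)^p,
\]
omitting the product if $e=0$. Then $dt/B$ is exact and $\bar B=t^{b+1}$. Counted with multiplicity, $B$ has at most $c=m(m+3)p$ irreducible factors. Any two distinct factors generate an ideal of $S[t]$ containing $\varpi$. Hence there is a partial fraction decomposition
\[
\frac{\varpi^c}{B}=\sum_F\frac{H_F}{F^{n_F}},\qquad H_F\in S[t],
\]
where $F$ runs over the monic irreducible factors and $n_F$ is the multiplicity of $F$.

The Cartier operator respects this decomposition, so $H_Fdt/F^{n_F}=dg_F$ for a function $g_F$ vanishing at infinity. We can take $g_F\in F^{1-n_F}S[t]$ if $F$ is linear, and $g_F\in F^{-p}S[t]$ otherwise. Map $S$ to $R/pR$ by $\varpi\mapsto\pi$, and lift $g_F$ to a function $\tilde g_F$ of the same shape over $R$. The group $\mu_m$ permutes the factors freely. Put
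\[
y_0=\prod_F(1+\lambda\pi^{-c}\tilde g_F),
\]
with one $F$ from each orbit. The factor belonging to $F$ has at most $n_F\deg F$ zeros and poles of order prime to $p$, so $y$ has at most $b+1$. For $\ell>2c$, both $\lambda^2\pi^{-2c}$ and $p\lambda\pi^{-c}$ lie in $\lambda\mm$. Hence $dy/y\equiv\lambda\,dT/T^{b+1}\bmod\lambda\mm$, and lemma \ref{lem:crit} applies.

(3) Every $n$ in the definition of $L$ is prime to $p$ and occurs as a jump. By (1) and (2), it suffices to show that $L>2m(m+3)p$. Put $b_i=(m-1)p-im$. For $m=2$ the numbers $b_1,b_2,b_3$ are pairwise coprime, so $L\geq(p-2)(p-4)(p-6)>20p$. For $m\geq3$ we have $L\geq b_1b_2b_3/2$, with $b_1>p$, $b_2\geq5m$ and $b_3\geq m+3$.
\end{proof}

\subsection{Examples}\label{sec:examples}

Let $p=5$ and $G=D_{125}$. The actions with lower jumps $9,189,4689$, considered in \cite{KT}, do not lift over $W(k)[\zeta_{125}]$ by theorem \ref{th:obs}. Since $9>5$, theorem \ref{th:main} shows that they all lift over $W(k)[\zeta_{5^n}]$ for large $n$. In contrast, the actions with lower jumps $3,63,1563$ lift over no cyclotomic ring.

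Our last example shows that the converse of theorem \ref{th:obs}(2) can fail for $q>p$, even for arbitrarily large $\ell$.

\begin{proposition}
Let $p=3$, and let $\rho$ be a $D_{27}$-action with $(u_1,u_2,u_3)=(1,5,15)$, for instance the one given by $(t^{-1},t^{-5},0)$. If $\rho$ lifts over $R$, then $2\mid\ell$ or $5\mid\ell$.
\end{proposition}
\begin{proof}
By the local-global principle, $X$ lifts to a $C_{27}$-cover of the $T$-line over $R$, with $\sigma(T)=-T$. Its subcovers of degree $3,9,27$ have $2,6,16$ branch points, all in $|T|<1$. Over a finite extension of $K$ it has an equation
\[
y^{27}=\prod_\xi\Big(\frac{1+\xi x}{1-\xi x}\Big)^{n_\xi},
\]
with one $\xi$ from each pair of opposite branch points. We can choose these to be a point $\xi_0$ with exponent $a$ prime to $3$, points $\eta_1,\eta_2$ with exponents $3a_1,3a_2$ where $a_i\equiv1\bmod3$, and points $\xi_1,\dots,\xi_5$ with exponent $9$. Since $\zeta_{27}\in K$, the elementary symmetric functions $e_1,\dots,e_5$ of $\xi_1,\dots,\xi_5$ lie in $K$.

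For odd $j$ put
\[
p_j=\sum_{i=1}^5\xi_i^j,\qquad Y_j=a_1\eta_1^j+a_2\eta_2^j,\qquad g_j=\frac{a\xi_0^j+3Y_j+9p_j}{27}.
\]
The cover is \'etale over $R[[x]]$, so $y^{1/2}=\exp(\sum g_jx^j/j)$ has integral coefficients and reduces to $1$. Writing it as $\prod(1-c_ix^i)^{-1}$ with $v(c_i)>0$, we obtain
\begin{equation}\label{eq:dwork}
v(g_j)>0,\qquad v(g_{3j}-g_j^3)>1 .
\end{equation}

\emph{The position of the branch points.} Let $B_r(T)$ be the monic polynomial whose roots are the branch points of the subcover of degree $3^r$. Let $Z$ be a parameter on this subcover above $|T|<1$, and let $\theta$ be an automorphism of order $3$ of the subcover. The forms $dT/B_r$ and $dZ/(\theta(Z)-Z)$ have the same divisor on $\Spec R[[Z]]$. Comparing residues gives $v(B_r'(\xi))=j+\frac12$ at a branch point $\xi$ of index $3^j$. Applied at $\xi_0$ for $r=1,2,3$, this gives
\[
v(\xi_0)=\tfrac32,\qquad v(\eta_1\eta_2)=v(e_5)=\tfrac12 .
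\]
Now $v(g_1)>0$ forces $v(\eta_1+\eta_2)=\frac12$, so $v(\eta_1)=v(\eta_2)=\frac14$. Let $\mu$ be the largest valuation among $\xi_1,\dots,\xi_5$. At a point with this valuation, the formula for $B_3'$ gives
\[
\tfrac32\geq2\mu+4\min(\mu,\tfrac14)+(1-\mu).
\]
Hence $\mu\leq\frac1{10}$, and all five points have valuation $\frac1{10}$.

\emph{The power sums.} From the valuations above, $v(Y_3)=\frac32$ and $v(Y_j)=(j+1)/4$ for $3\nmid j$. By eq.~(\ref{eq:dwork}) we get $v(p_3)=\frac12$ and $v(p_7)\geq1$. Since $p_{3j}\equiv p_j^3\bmod3$, it follows that $v(p_1)=\frac16$ and $v(p_9)\geq1$. For $j=11,13$ the definition of $g_{3j}$ shows that $v(g_{3j})>1$. So $v(g_j)>\frac13$ by eq.~(\ref{eq:dwork}), and $v(p_j)>\frac43$.

Suppose that $5\nmid\ell$. Divide $\xi_1,\dots,\xi_5$ by a fifth root of $e_5$, keeping the notation $e_i,p_j$ for the rescaled quantities, and put $v'=60v$. Then $e_5=1$. The value group of $K$ is $\frac1{18\ell}\Z$, which does not contain $i/10$ for $1\leq i\leq4$. So $v'(e_i)>0$ for these $i$. Our estimates become
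\begin{gather*}
v'(p_1)=4,\qquad v'(p_{13})>2,\\
v'(p_j)>4\quad\text{for }j=3,7,9,11,
\end{gather*}
where $p_1=e_1$. Write $\prod(1-\xi_i^2x^2)=\sum\beta_ix^i$, so that
\[
\beta_2=2e_2-e_1^2,\quad\beta_6=2e_2e_4-e_3^2-2e_1,\quad\beta_8=e_4^2-2e_3,\quad\beta_{10}=-1 .
\]
Logarithmic differentiation of $\prod(1+\xi_ix)/(1-\xi_ix)$ gives
\begin{multline*}
\Big(\sum\beta_ix^i\Big)\Big(\sum_{j\text{ odd}}p_jx^j\Big)=e_1x+(3e_3-e_1e_2)x^3\\
+(5+e_2e_3-3e_1e_4)x^5+(3e_2-e_3e_4)x^7+e_4x^9 .
\end{multline*}
The coefficient of $x^5$ shows that $p_5$ reduces to $-1$. Put $\nu=\min(v'(e_4),1)$. The coefficients of $x^{13}$, $x^7$ and $x^{11}$ give, in turn,
\[
v'(e_3+e_4^2)>2\nu,\qquad v'(e_2-e_4^3)>3\nu,\qquad v'(e_1-e_4^4)>4\nu .
\]
Since $v'(e_1)=4$, the last inequality forces $v'(e_4)=1$. Before rescaling, $e_4$ was therefore an element of $K$ of valuation $\frac4{10}+\frac1{60}=\frac5{12}$. This number lies in $\frac1{18\ell}\Z$ only if $\ell$ is even.
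\end{proof}

\end{document}
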